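\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\uz}{\underline{\zeta}}
\newcommand{\ue}{\underline{\eta}}
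\newcommand{\av}[1]{\langle #1 \rangle}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\KdV}{\mathrm{KdV}}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1.} \emph{#2}\ }

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\begin{document}

\title{Stability in the energy space for chains and collisions\\ of capillary-gravity solitary water waves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that sums of small solitary waves of the two-dimensional water wave system with strong surface tension are orbitally stable in the energy space, provided the waves are far apart and recede from one another. Their number and their directions of propagation are arbitrary. The estimates hold on the whole interval of existence of the solution, require no a priori bound on the slope or on any higher norm, and are uniform in the long-wave limit. We deduce that such waves survive overtaking and head-on collisions.
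\end{abstract}

\section{Introduction}

We study a two-dimensional layer of inviscid, incompressible and irrotational fluid, which moves under gravity and surface tension. Depth, density and gravity are normalized to one. The only remaining parameter is the Bond number $\beta$, and we assume throughout that
$$\gamma := \beta - \tfrac13 > 0.$$
The fluid occupies the domain $\Omega = \{-1 < y < \eta(t,x)\}$. Its velocity is $\bu = (u,w) = \nabla\phi$, where $\phi$ is harmonic and $w = 0$ on the bottom. In terms of $\eta$ and $\psi := \phi|_{y=\eta}$, the equations of motion are
\begin{equation}\label{WW}\tag{WW}
\eta_t = w - u\eta_x, \qquad \psi_t = -\eta - \cN + \beta\,\partial_x A'(\eta_x),
\end{equation}
where $u$ and $w$ are evaluated at $y = \eta$, and
$$\cN := \tfrac12(u^2 - w^2) + \eta_x uw, \qquad A(s) := \sqrt{1+s^2} - 1.$$
By a \emph{solution} on a time interval we mean one for which $\eta$ and $\psi_x$ are continuous with values in $H^5(\R)$, and $\inf_x \eta > -1$ at each time. Smooth data give rise to such solutions locally in time (see \cite{Lannes}). This regularity only serves to integrate by parts, and never enters an estimate. Solutions conserve the energy and the momentum,
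$$E := \frac12\int_\Omega |\bu|^2 + \int_\R \Big(\frac{\eta^2}{2} + \beta A(\eta_x)\Big), \qquad P := \int_\R \eta\psi_x.$$

Amick and Kirchg\"assner \cite{AK} constructed small solitary waves of \eqref{WW}. Mielke \cite{Mielke} and Buffoni \cite{Buffoni} proved orbital stability results for a single wave. They are conditional in two respects: the solution must exist, and $\eta$ must stay bounded in a Sobolev norm which the energy does not control. Later results for other solitary water waves are also conditional (see e.g. \cite{GW,VWW,GLLWY}). Less is known about several waves. Ming, Rousset and Tzvetkov \cite{MRT} constructed solutions which converge to a sum of two solitary waves as $t \to +\infty$. Schneider and Wayne \cite{SW} showed that smooth waves of amplitude $\eps^2$ and width $\eps^{-1}$ obey two Korteweg-de Vries equations, which describes their collisions during a time of order $\eps^{-3}$. For experiments and computations on collisions of gravity waves, see \cite{CGHHS}. To our knowledge, it was not known whether a sum of two solitary waves of \eqref{WW} is stable, nor what becomes of colliding waves beyond that time scale.

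We answer both questions for small waves, on the whole interval of existence of the solution and without any a priori bound. The key idea is taken from the work of B\'ethuel, Gravejat and Smets \cite{BGS} on chains of dark solitons of the Gross-Pitaevskii equation, which builds on the method of Martel, Merle and Tsai \cite{MMT}. When solitons are slower than all linear waves, the momentum located on the right of a point moving between two of them is almost monotone in time.

\subsection{Solitary wave solutions}

For $\lambda > 0$, the function
$$Q_\lambda(X) := -\lambda\sech^2\Big(\frac12\sqrt{\frac\lambda\gamma}\,X\Big)$$
solves $-\gamma Q'' + \lambda Q + \frac32 Q^2 = 0$. It is the leading profile of the following waves.

\begin{theorem}[\cite{AK}; see also \cite{Mielke,RT,MRT}]\label{thm:AK}
Let $\lambda > 0$ and $c = \pm(1 - \lambda\eps^2/2)$. For $\eps$ small enough, \eqref{WW} has a solution $(\eta_c,\psi_c)(x - ct)$ with $\eta_c$ even and $\psi_c'$ exponentially decaying. There are positive constants $\mu$ and $C_k$, independent of $\eps$, such that for all $k \ge 0$,
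$$|\partial_x^k\eta_c(x)| \le C_k\eps^{2+k}e^{-\mu\eps|x|}, \qquad |\eta_c(x) - \eps^2Q_\lambda(\eps x)| \le C_0\eps^4e^{-\mu\eps|x|}.$$
\end{theorem}

By interpolation, the derivative of $\eta_c - \eps^2Q_\lambda(\eps\,\cdot)$ is also bounded by $C\eps^4e^{-\mu\eps|x|}$. We are free to decrease $\mu$.

\subsection{Stream function and energy distance}

We describe the velocity by the stream function $\theta(x,y) := \int_{-1}^y u(x,y')\,dy'$. It is harmonic, it vanishes on the bottom, and $\bu = (\theta_y,-\theta_x)$. Setting $m := \theta|_{y=\eta}$, the first equation in \eqref{WW} reads $\eta_t = -m_x$. Green's formula gives
\begin{equation}\label{green}
\int_\R Z(x,\eta(x))\,\psi_x\,dx = \int_\Omega\nabla\theta\cdot\nabla Z
\end{equation}
for every Lipschitz function $Z \in H^1(\Omega)$ which vanishes on the bottom.

The stream function $\theta_c$ of a solitary wave satisfies
\begin{equation}\label{steady}
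\theta_c = c\eta_c, \qquad c\,\partial_y\theta_c - \tfrac12|\nabla\theta_c|^2 = \eta_c - \beta\,\partial_xA'(\eta_c') \qquad \text{on } y = \eta_c.
\end{equation}
Write $\theta_c = (1+y)c\eta_c/(1+\eta_c) + \tilde\theta_c$. The remainder $\tilde\theta_c$ vanishes on both boundaries, and its Laplacian is bounded, with its derivatives, by $C\eps^4e^{-\mu\eps|x|}$. The maximum principle, with barriers $C\eps^4e^{\pm\mu\eps x}\cos y$, and the Schauder estimates give
\begin{equation}\label{thetac}
|\nabla^k\tilde\theta_c| \le C\eps^4e^{-\mu\eps|x|}, \qquad 0 \le k \le 3.
\end{equation}
We extend $\tilde\theta_c$ above the surface by a higher order reflection in $y$ and a cut-off, so that \eqref{thetac} still holds. This defines $\theta_c$ for all $y \ge -1$. On $-1 \le y \le 1$, we have
\begin{equation}\label{laplace}
|\Delta\theta_c| \le C\eps^4e^{-\mu\eps|x|}\,(y - \eta_c(x))_+.
\end{equation}

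Given a pair $R = (\eta^*,\theta^*)$, with $\theta^*$ defined for $y \ge -1$, we always write
$$\zeta := \eta - \eta^*, \qquad f := \theta - \theta^*.$$
The \emph{energy distance} $d(t;R)$ from the solution at time $t$ to $R$ is defined by
$$d(t;R)^2 := \int_\R\big(\zeta^2 + A(\zeta_x)\big) + \int_\Omega|\nabla f|^2.$$
Since $A$ grows linearly, a solution can be close to $R$ while having arbitrarily large slopes.

\subsection{Statement of the main results}

We fix $N \ge 1$ distinct pairs $(s_j,\lambda_j) \in \{\pm1\}\times(0,+\infty)$ and set
$$c_j := s_j\big(1 - \lambda_j\eps^2/2\big).$$
We label the pairs so that $c_1 < \dots < c_N$ for small $\eps$, and we fix $\nu > 0$ such that $c_{j+1} - c_j \ge \nu\eps^2$ and $1 - |c_j| \ge \nu\eps^2$. For $\ba \in \R^N$, the chain with positions $\ba$ is
$$R_\ba = (\eta^\ba,\theta^\ba) := \sum_{j=1}^N\big(\eta_{c_j}(x - a_j),\,\theta_{c_j}(x - a_j,y)\big).$$
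We consider initial positions $\bx^0$ such that, for some $L \ge 1$,
\begin{equation}\label{separ}
x^0_{j+1} - x^0_j \ge L\,(c_{j+1} - c_j)\,\eps^{-3}, \qquad 1 \le j \le N-1.
\end{equation}
Set $x_j(t) := x_j^0 + c_jt$ and $\ell_j := x_{j+1} - x_j$. Fix a smooth function $b_0 \ge 0$ supported in $[\frac13,\frac23]$ with $\int b_0^2 = 1$. For $t \ge 0$, we define walls between the waves and a field of speeds by
$$\chi_j(t,x) := \int_{-\infty}^{(x - x_j(t))/\ell_j(t)}b_0^2, \qquad V := c_1 + \sum_{j=1}^{N-1}(c_{j+1} - c_j)\chi_j.$$
Thus $V = c_j$ around the $j$-th wave, and $1 - V^2 \ge \nu\eps^2$. With $R = R_\ba$, the scaled distance $\rho(t,\ba)$ is defined by
\begin{equation}\label{rho}
\eps^5\rho(t,\ba)^2 := \int_\R\big((1 - V^2)\zeta^2 + A(\zeta_x)\big) + \int_\Omega\big(f_x^2 + (f_y - V\zeta)^2\big).
\end{equation}
Each solitary wave has size of order one for this distance. If $\rho \le 1$ or $d \le \eps^{5/2}$, then (see \eqref{sup} below)
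\begin{equation}\label{compare}
C^{-1}\eps^{-3/2}d \le \rho \le C\eps^{-5/2}d, \qquad \|\zeta\|_{L^\infty} \le C\eps^2\rho.
\end{equation}
Our first result is the stability of ordered chains.

\begin{theorem}\label{thm:chain}
There exist positive numbers $\eps^*$, $\alpha^*$, $L^*$, $\mu^*$ and $K^*$, depending only on $\beta$ and on the pairs $(s_j,\lambda_j)$, with the following property. Let $0 < \eps \le \eps^*$, and let $\bx^0$ satisfy \eqref{separ} with $L \ge L^*$. Let $(\eta,\psi)$ be a solution to \eqref{WW} on $[0,T)$, $T \le +\infty$, such that
$$\alpha := \rho(0,\bx^0) \le \alpha^*.$$
Then, for every $t \in [0,T)$, there is $\ba(t) \in \R^N$ such that
\begin{align}
\rho(t,\ba(t)) &\le K^*\big(\alpha + e^{-\mu^*L}\big),\label{main1}\\
\max_j|a_j(t) - x_j^0 - c_jt| &\le K^*\big(\alpha + e^{-\mu^*L}\big)\big(\eps^{-1} + \eps^2t\big).\label{main2}
\end{align}
\end{theorem}

For fixed $\eps$, the distances $\rho$ and $d$ are equivalent, so this is orbital stability in the energy space. It applies in particular to perturbations of the solutions of \cite{MRT}, from any sufficiently large time on.

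The uniformity in $\eps$ allows us to treat collisions. Let $q^+$ and $q^-$ be multi-soliton solutions of
\begin{equation}\label{KdV}\tag{KdV}
2q_\tau + 3qq_X - \gamma q_{XXX} = 0,
\end{equation}
with respective parameters $\{\lambda_j : s_j = 1\}$ and $\{\lambda_j : s_j = -1\}$. One of them may be zero. They have the form $-4\gamma\,\partial_X^2\log F$, where $F$ is an explicit sum of exponentials with positive coefficients \cite{Hirota,Miura}. We use two classical consequences of this formula. First,
\begin{equation}\label{kdv1}
|\nabla^k_{\tau,X}q^s| \le C_k\sum_{s_j = s}e^{-\mu|X + \lambda_j\tau/2|}, \qquad s = \pm, \quad k \ge 0.
\end{equation}
Second, there are phases $X_j^+$ and $X_j^-$ such that
\begin{equation}\label{kdv2}
\Big\|q^s(\tau) - \sum_{s_j = s}Q_{\lambda_j}\big(\cdot + \tfrac12\lambda_j\tau - X_j^\pm\big)\Big\|_{H^1} \le Ce^{-\mu|\tau|} \quad \text{for } \pm\tau \ge 0.
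\end{equation}
Evaluating $q^\pm$ at $(\tau,X) = (\eps^3t,\eps(\pm x - t))$, we set
$$R^\KdV(t) := \big(\eps^2(q^+ + q^-),\ \eps^2(1+y)(q^+ - q^-)\big).$$
In this profile, waves of the same family overtake each other, and the two families collide head-on.

\begin{theorem}\label{thm:collision}
There exist positive numbers $\alpha_*$, $\kappa_*$, $\tau_*$ and $K_*$, depending only on $\beta$ and $q^\pm$, with the following property. Let $(\eta,\psi)$ be a solution to \eqref{WW} on an interval $I \ni 0$ such that
$$\alpha := \eps^{-5/2}d(0;R^\KdV(0)) + \eps \le \alpha_*,$$
and set $t_1 := \tau_*|\log\alpha|\,\eps^{-3}$. For $t \in I$ with $|t| \le t_1$, we have
$$d(t;R^\KdV(t)) \le K_*\alpha^{1/2}\eps^{5/2}.$$
For $t \in I$ with $\pm t \ge t_1$, there is $\ba(t) \in \R^N$ such that
\begin{gather*}
\eps^{-3/2}d(t;R_{\ba(t)}) + \eps^{-2}\|\eta(t) - \eta^{\ba(t)}\|_{L^\infty} \le K_*\alpha^{\kappa_*},\\
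\max_j\big|a_j(t) - c_jt - s_jX_j^\pm/\eps\big| \le K_*\alpha^{\kappa_*}\eps^2|t|.
\end{gather*}
\end{theorem}

The same $N$ waves are therefore present before and after the collisions, with a small relative error, for as long as the solution exists. For instance, let $\eta(0)$ be the first component of $R^\KdV(0)$, and let $\theta(0)$ be the harmonic function with the same boundary values as the second component. Then $\alpha = \cO(\eps)$.

\begin{remark}
We do not prove global existence, which is open even near one solitary wave. The two theorems say that as long as the surface is a smooth graph, no growth of its slope or of higher norms can destroy the chain. We do not address asymptotic stability, waves of large amplitude, or the case $\beta \le 1/3$.
\end{remark}

\subsection{Elements in the proofs}

We start with a heuristic account of the mechanism of \cite{BGS}, in the case of two waves. A solitary wave minimizes $E$ at fixed $P$, and $dE = c\,dP$ along the family. If an amount $\Delta$ of momentum passes from the left wave to the right one, the energy of the pair changes by $(c_2 - c_1)\Delta$ at first order. Energy is thus released to the perturbation only when $\Delta < 0$. Now the square of the frequency of linear waves is $(1+\beta k^2)k\tanh k$. For $\beta > 1/3$, their group velocity has modulus at least one, and their momentum has the sign of this velocity. When they cross a wall whose speed lies in $(-1,1)$, they can only increase the momentum on its right. Hence $\Delta \ge 0$.

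Three obstacles arise for \eqref{WW}. First, the flux of momentum has no sign once the surface is steep. We add to the momentum a multiple of a high-frequency part of $\int\eta\psi$, in the manner of Morawetz, and obtain a flux which is positive for all slopes. The density and flux from which we start are those of Alazard, Ifrim and Tataru \cite{AIT}, who proved local energy decay for small Bond number and solutions which are small in a norm above the energy. For the identity satisfied by $\int\eta\psi$ and its Rellich-type structure, see \cite{BO,AZ}.

Second, the energy is not a smooth functional on the energy space. We avoid expanding the Dirichlet-Neumann operator, and use instead \eqref{green} with explicit test functions built on a Lipschitz minorant of the surface.

Third, the positions of the waves must be followed without any control on the slope. We do so by a relative energy inequality, in the spirit of \cite{Dafermos,FH}. The same inequality carries the solution through the collisions. The plan of matching an approximate collision with the stability of the outgoing waves goes back to \cite{MM,Mizumachi}, for other equations.

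From now on, $C$ and $\cO$ refer to constants which depend only on $\beta$ and the pairs $(s_j,\lambda_j)$, and on $q^\pm$ when these are involved. We always assume that $\eps$ is small and $L$ is large, in terms of the same data, and we set
$$\iota := e^{-\mu\nu L/20}.$$

\renewcommand{\thesubsubsection}{\Alph{subsubsection}}
\subsubsection{Admissible positions}

For $t \ge 0$, let
$$\cP(t) := \Big\{\ba \in \R^N : \max_j|a_j - x_j(t)| \le \frac{\nu}{10}\big(L\eps^{-1} + \eps^2t\big)\Big\}.$$
By \eqref{separ}, we have $|a_j - x_j(t)| \le \ell_k(t)/10$ for all $j$, $k$ and $\ba \in \cP(t)$.

\begin{lemma}\label{lem:pos}
Let $\ba,\ba' \in \cP(t)$. Then
$$\|\eta^\ba - \eta^{\ba'}\|_{L^2} \ge C^{-1}\eps^{3/2}\min\{1,\eps|\ba - \ba'|\}.$$
If $\rho(t,\ba) \le 1$, then $\rho(t,\ba') \le C\big(\rho(t,\ba) + \eps|\ba - \ba'|\big)$.
\end{lemma}

\subsubsection{Almost minimizing properties of a chain}

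Set $\chi_0 := 1$, $\chi_N := 0$ and
$$I_j := \int_\R\chi_j\,\eta\psi_x, \qquad P_j := I_{j-1} - I_j.$$
Our Lyapunov functional is
\begin{equation}\label{F}
\cF := E - \int_\R V\eta\psi_x = E - c_1P - \sum_{j=1}^{N-1}(c_{j+1} - c_j)I_j.
\end{equation}
Let $E_j^*$ and $P_j^*$ be the energy and the momentum of the $j$-th solitary wave, and set
$$\cF^* := \sum_{j=1}^N(E_j^* - c_jP_j^*), \qquad \Pi := \eps^{-3}\sum_{j=1}^N|P_j - P_j^*|.$$

\begin{prop}\label{prop:coer}
There exist positive numbers $\rho_1$ and $\Lambda$ such that, if $\ba \in \cP(t)$ and $\rho := \rho(t,\ba) \le \rho_1$, then
\begin{equation}\label{upper}
\cF \le \cF^* + C\eps^5(\rho^2 + \iota), \qquad \Pi \le C(\rho + \iota).
\end{equation}
If moreover
\begin{equation}\label{orth}
\int_\R(\eta - \eta^\ba)\,\eta_{c_j}'(\cdot - a_j) = 0, \qquad 1 \le j \le N,
\end{equation}
then
\begin{equation}\label{lower}
\cF \ge \cF^* + \eps^5\big(\Lambda\rho^2 - C\Pi^2 - C\iota\big).
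\end{equation}
\end{prop}

\subsubsection{Monotonicity formula}

For $1 \le j \le N-1$, let $\cW_j(t) := [x_j + \frac14\ell_j,\,x_j + \frac34\ell_j]$ and
$$\cD_j(t) := \int_{\cW_j}\Big(\eps^2\eta^2 + A(\eta_x) + \int_{-1}^\eta(\eps^2u^2 + w^2)\,dy\Big)dx.$$

\begin{prop}\label{prop:mono}
There exists $\omega_0 > 0$ with the following property. Assume that, on some time interval, $\cD_j \le 1$ and $|\eta| \le \omega_0\eps^2$ on $\cW_j$. Then there is a function $\tilde I_j$ of class $C^1$ on this interval such that
$$|\tilde I_j - I_j| \le \frac{C\cD_j}{\eps\ell_j}, \qquad \frac{d\tilde I_j}{dt} \ge -\frac{C\cD_j}{\eps\ell_j^2}.$$
\end{prop}

\subsubsection{Comparison with approximate solutions}

Let $R(t) = (\eta^*,\theta^*)$ and $p^*$ be functions of class $C^3$ and $C^2$ respectively, which decay exponentially in $x$ with their derivatives, and such that $\theta^* = 0$ on the bottom. Set $\bU = (U,W) := (\theta^*_y,-\theta^*_x)$. We define the residuals
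\begin{gather*}
r_1 := \eta^*_t + \partial_x[\theta^*(x,\eta^*)], \qquad \mathbf r_2 := \bU_t + \bU\cdot\nabla\bU + \nabla p^*,\\
r_3 := p^*(x,\eta^*) - \eta^* + \beta\,\partial_xA'(\eta_x^*),
\end{gather*}
and $\Res := \|r_1\|_{H^1(\R)} + \|\mathbf r_2\|_{L^2(\Omega)} + \|\partial_xr_3\|_{L^2(\R)}$.

\begin{prop}\label{prop:rel}
Assume that, on some time interval and for $-1 \le y \le 1$,
\begin{gather*}
|\eta| + |\eta^*| + |\bU| = \cO(\eps^2),\\
|\eta^*_x| + |\eta^*_{xx}| + |\eta^*_{xt}| + |\nabla\bU| + |\nabla^2\bU| + |p^*_y| + |\nabla p^*_y| = \cO(\eps^3).
\end{gather*}
Then there is a function $\cE$ such that $C^{-1}\cE(t) \le d(t;R(t))^2 \le C\cE(t)$ and
$$\Big|\frac{d\cE}{dt}\Big| \le C\big(\eps^3\cE + \Res\,\cE^{1/2}\big).$$
\end{prop}

We apply it to a freely moving chain, with $\bc := (c_1,\dots,c_N)$, and to the Korteweg-de Vries profile.

\begin{cor}\label{cor:chain}
Let $0 \le t_0 \le t \le t_0 + \eps^{-3}$ and $\ba \in \cP(t_0)$. If $\eta = \cO(\eps^2)$ on $[t_0,t]\times\R$, then
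$$d\big(t;R_{\ba + (t - t_0)\bc}\big) \le C\big(d(t_0;R_\ba) + \eps^{3/2}\iota\big).$$
\end{cor}

\begin{cor}\label{cor:kdv}
There exists $C_1 \ge 1$ such that
$$d(t;R^\KdV(t)) \le C_1e^{C_1\eps^3|t|}\big(d(0;R^\KdV(0)) + \eps^{7/2}\big)$$
at every time $t$ of existence for which the right-hand side is at most $\eps^{5/2}$.
\end{cor}

\subsubsection{Proof of Theorem \ref{thm:chain} completed}

The function $\rho_{\min}(t) := \min_{\ba \in \cP(t)}\rho(t,\ba)$ is continuous, and $\rho_{\min}(0) \le \alpha$. Let $\rho_2$ be a small constant, let $\alpha^* \le \rho_2/2$, and let $T' < T$ be such that $\rho_{\min} \le \rho_2$ on $[0,T']$. We prove \eqref{main1} and \eqref{main2} on $[0,T']$, with $\ba(t) \in \cP(t)$ and with $K^*$ independent of $\rho_2$ and $T'$. It then suffices to choose $\alpha^*$ and $L^*$ so that $K^*(\alpha^* + e^{-\mu^*L^*}) < \rho_2$, and to argue by continuity.

\step{1}{Choice of the positions.}
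For $t \in [0,T']$, let $\ba(t)$ be a minimizer of $\|\eta(t) - \eta^\ba\|_{L^2}$ over $\cP(t)$. By the first part of Lemma \ref{lem:pos}, it lies within $C\rho_{\min}(t)/\eps$ of a minimizer of $\rho(t,\cdot)$. By the second part,
$$M := \sup_{[0,T']}\rho(t,\ba(t)) \le C\rho_2.$$
In the same way, $\eps|\ba(0) - \bx^0| \le C\alpha$. By \eqref{compare}, $\eta = \cO(\eps^2)$ on $[0,T']\times\R$.

Let $0 \le t_0 \le t \le \min\{T',t_0 + \eps^{-3}\}$. The point $\ba(t_0) + (t - t_0)\bc$ belongs to $\cP(t)$. Corollary \ref{cor:chain}, \eqref{compare} and Lemma \ref{lem:pos} give
$$\eps|\ba(t) - \ba(t_0) - (t - t_0)\bc| \le C(M + \iota).$$
Summing over consecutive intervals, we obtain
\begin{equation}\label{drift}
\max_j|a_j(t) - x_j(t)| \le C(\alpha + M + \iota)(\eps^{-1} + \eps^2t).
\end{equation}
For $\rho_2$ small and $L$ large, $\ba(t)$ is therefore an interior point of $\cP(t)$. In particular it satisfies \eqref{orth}.

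\step{2}{Transfer of momentum.}
The interval $\cW_j$ is at distance at least $\ell_j/7 \ge \nu L/(7\eps)$ from every $a_k(t)$. By Theorem \ref{thm:AK}, \eqref{thetac}, \eqref{rho} and \eqref{compare},
$$\sup_{\cW_j}|\eta| \le C\eps^2(M + \iota), \qquad \cD_j \le C\eps^5(M^2 + \iota).$$
Hence Proposition \ref{prop:mono} applies. Set $\Delta_j(t) := \eps^{-5}(c_{j+1} - c_j)(I_j(t) - I_j(0))$. Since $\ell_j' = c_{j+1} - c_j \le 2$ and $\eps\ell_j(0) \ge \nu L$, integration in time yields
\begin{equation}\label{Delta}
\Delta_j(t) \ge -C\,\frac{M^2 + \iota}{L}.
\end{equation}

\step{3}{Conclusion.}
By \eqref{F} and the conservation of $E$ and $P$, we have $\cF(t) + \eps^5\sum_j\Delta_j(t) = \cF(0)$. We use \eqref{upper} at time $0$ with positions $\bx^0$, \eqref{lower} at time $t$, and \eqref{Delta}. This gives
\begin{equation}\label{close}
\rho(t,\ba(t))^2 + \sum_j|\Delta_j(t)| \le C\Big(\alpha^2 + \iota + \frac{M^2}{L} + \Pi(t)^2\Big).
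\end{equation}
Since $I_0 = P$, $I_N = 0$ and $c_{j+1} - c_j \ge \nu\eps^2$, we also have $\Pi(t) \le \Pi(0) + C\sum_j|\Delta_j(t)|$. By \eqref{upper}, $\Pi(0) \le C(\alpha + \iota)$ and $\Pi(t) \le C(M + \iota)$. Inserting these bounds in \eqref{close}, we get $\Pi(t) \le C(\alpha + \iota + M^2)$. A second use of \eqref{close} gives
$$M^2 \le C\Big(\alpha^2 + \iota + \frac{M^2}{L} + M^4\Big).$$
For $\rho_2$ small and $L$ large, it follows that $M \le C(\alpha + \iota^{1/2})$. Together with \eqref{drift}, this proves \eqref{main1} and \eqref{main2} with $\mu^* = \mu\nu/40$. \qed

\subsubsection{Proof of Theorem \ref{thm:collision} completed}

The map $(\eta,\theta)(t,x,y) \mapsto (\eta,\theta)(-t,-x,y)$ preserves \eqref{WW} and each solitary wave. It replaces $q^\pm(\tau,X)$ by the multi-solitons $q^\pm(-\tau,-X)$. We may therefore restrict to $t \ge 0$.

Set $\tau_* := 1/(2C_1)$ and $\tau_1 := \eps^3t_1 = \tau_*|\log\alpha|$. For $\alpha_*$ small, Corollary \ref{cor:kdv} gives the first estimate. Assume that $t_1 \in I$. The positions $x_j^1 := c_jt_1 + s_jX_j^+/\eps$ satisfy \eqref{separ} with $L = \tau_1/2$. We take $t_1$ as initial time in Theorem \ref{thm:chain}, and estimate the corresponding distance $\rho$ to $R_{\bx^1}$.

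By Theorem \ref{thm:AK}, \eqref{thetac} and \eqref{kdv2},
$$R^\KdV(t_1) - R_{\bx^1} = \sum_\pm\big(\zeta^\pm,\pm(1+y)\zeta^\pm\big) + R',$$
where $R'$ has size $\cO(\eps^{7/2})$ in $H^1(\R)\times H^1(\Omega)$, and
$$\eps^2\|\zeta^\pm\|^2_{L^2} + \|\zeta^\pm_x\|^2_{L^2} \le C\eps^5e^{-2\mu\tau_1}, \qquad |\zeta^\pm| \le C\eps^2\sum_{s_j = \pm1}e^{-\mu\eps|x - x_j^1|}.$$
The contribution of $(\zeta^\pm,\pm(1+y)\zeta^\pm)$ to \eqref{rho} is at most $C\int\big((1\mp V)(\zeta^\pm)^2 + (\zeta_x^\pm)^2\big)$. When $s_j = \pm1$, we have $1\mp V \le C\eps^2 + |V - c_j|$. By \eqref{inter} below, this contribution is therefore $\cO(\eps^5(e^{-2\mu\tau_1} + \iota))$. Altogether,
$$\rho \le C\big(\alpha^{1/2} + \eps + e^{-\mu\tau_1} + \iota^{1/2}\big),$$
which is bounded by a positive power of $\alpha$, as is $e^{-\mu^*L}$. The remaining estimates follow from Theorem \ref{thm:chain} and \eqref{compare}, since $\eps^{-1} \le \eps^2t$ for $t \ge t_1$. \qed

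\subsection{Outline of the paper}

Section \ref{sec:min} is time-independent. It contains the construction of the test functions and the proofs of Lemma \ref{lem:pos} and Proposition \ref{prop:coer}. Section \ref{sec:dyn} uses the equations, and proves Propositions \ref{prop:mono} and \ref{prop:rel} and Corollary \ref{cor:chain}. The long-wave computation behind Corollary \ref{cor:kdv} is done in Appendix \ref{sec:kdv}.

\numberwithin{equation}{section}
\numberwithin{lemma}{section}

\section{Minimizing properties close to a chain}\label{sec:min}

\subsection{Test functions under a steep surface}

We have $|s| \le CA(s)^{1/2}$ for $|s| \le 1$, and $|s| \le CA(s)$ for $|s| \ge 1$. Hence
\begin{equation}\label{sup}
\|\zeta\|_{L^\infty}^2 \le \int_\R|\zeta\zeta_x| \le C\|\zeta\|_{L^2}\Big(\int_\R A(\zeta_x)\Big)^{1/2} + C\|\zeta\|_{L^\infty}\int_\R A(\zeta_x).
\end{equation}
Together with $1 - V^2 \ge \nu\eps^2$, this gives \eqref{compare}. We also record that, for $|s^*| \le 1$ and $s \in \R$,
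\begin{equation}\label{A1}
|A'(s) - A'(s^*) - A''(s^*)(s - s^*)| \le CA(s - s^*).
\end{equation}
Integrating in $s^*$ at fixed $s - s^*$, we deduce that
\begin{equation}\label{A2}
\cA(s,s^*) := A(s) - A(s^*) - A'(s^*)(s - s^*) = \big(1 + \cO(|s^*|)\big)A(s - s^*).
\end{equation}

The quantity $\int A(\zeta_x)$ does not control the $H^{1/2}$ norm of $\zeta$, so that no linear extension of $\zeta$ is suitable in \eqref{green}. We use the following variant of the rising sun lemma.

\begin{lemma}\label{lem:sun}
Let $0 < \delta \le 1$ and $\zeta \in H^2(\R)$, with $\|\zeta\|_{L^\infty} \le \delta/4$. Set
$$\uz(x) := \inf_{x' \in \R}\big(\zeta(x') + \delta|x - x'|\big), \qquad \cB := \{\uz < \zeta\}.$$
Then $\uz$ is $\delta$-Lipschitz and $\|\uz\|_{L^\infty} \le \|\zeta\|_{L^\infty}$. Each connected component $J$ of $\cB$ has length at most one, $|\uz_x| = \delta$ almost everywhere on $J$, and
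$$\int_J\Phi(\uz_x) \le \int_J\Phi(\zeta_x)$$
for every even convex function $\Phi$.
\end{lemma}

\begin{proof}
The first two claims are clear. The infimum is attained at a point $x'$ with $|x - x'| \le 1/2$. The Lipschitz bound gives $\uz(x') \ge \zeta(x')$, so that $x' \notin \cB$. It follows that $J = (x_-,x_+)$ has length at most one, and that
$$\uz(x) = \min\{\zeta(x_-) + \delta(x - x_-),\ \zeta(x_+) + \delta(x_+ - x)\} \quad \text{on } J.$$
Let $x_0 \in [x_-,x_+]$ be the apex of this tent. Since $\zeta(x_0) \ge \uz(x_0)$, the mean of $\zeta_x$ is at least $\delta$ on $(x_-,x_0)$ and at most $-\delta$ on $(x_0,x_+)$. We conclude by Jensen's inequality on these two intervals.
\end{proof}

Since $\uz_x = \zeta_x$ almost everywhere outside $\cB$, we obtain in particular
\begin{equation}\label{bad}
A(\delta)|\cB| \le \int_\R A(\uz_x) \le \int_\R A(\zeta_x).
\end{equation}
Assume now that $\eta = \eta^* + \zeta$, with $|\eta^*| + |\zeta| = \cO(\eps^2)$ and $\eta_x^* = \cO(\eps^3)$. For a fixed $\delta$, we set $\ue := \eta^* + \uz$ and
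\begin{equation}\label{z}
z(x,y) := \begin{cases}(1+y)\,\uz/(1+\ue) & \text{if } -1 \le y \le \ue,\\ y - \eta^* & \text{if } \ue \le y \le \eta.\end{cases}
\end{equation}
This function is Lipschitz. It vanishes on the bottom, it equals $\zeta$ on the surface, and $|z| \le \max\{|\zeta|,|\uz|\}$. Writing $\av{F} := \int_{-1}^\eta F\,dy$, we compute
\begin{equation}\label{z2}
\av{z_y^2} = \frac{\uz^2}{1+\ue} + \zeta - \uz, \qquad \av{z_x^2} = \frac{\big((1+\eta^*)\uz_x - \eta_x^*\uz\big)^2}{3(1+\ue)} + (\eta_x^*)^2(\zeta - \uz).
\end{equation}
By \eqref{bad}, it follows that
\begin{equation}\label{z3}
\|z\|^2_{H^1(\Omega)} \le C\int_\R\big(\zeta^2 + A(\zeta_x)\big).
\end{equation}

\subsection{Interactions between the waves}

Let $\ba \in \cP(t)$. We write $(\eta_j,\theta_j)$ for the $j$-th term of $R_\ba$, and we set
$$e_j := e^{-\mu\eps|x - a_j|}, \qquad \fe := \sum_je_j^{1/2}, \qquad \varphi_j := \chi_{j-1} - \chi_j.$$
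Then $\|\fe\|_{L^p} \le C\eps^{-1/p}$. We claim that $V_x = \cO(\eps^3)$ and that, for $j \ne k$,
\begin{equation}\label{inter}
\begin{gathered}
e_je_k + (1 - \varphi_j)e_j + \varphi_ke_j \le C\iota\fe,\\
|V - c_j|e_j + |1 - c_jc_k|e_je_k + \eps^{-1}|V_x|e_j \le C\eps^2\iota\fe.
\end{gathered}
\end{equation}
Indeed, set $D_k := (c_{k+1} - c_k)/\eps^2 \ge \nu$, so that $\eps\ell_k \ge D_kL$ by \eqref{separ}. This gives the bound on $V_x$. In the sum
$$V - c_j = \eps^2\sum_kD_k(\chi_k - \mathbf 1_{k<j}),$$
the $k$-th term is supported at distance at least $\ell_k/5$ from $a_j$. There we have $D_ke_j^{1/2} \le D_ke^{-\mu D_kL/10} \le C\iota$. The terms with $\varphi_j$ and $V_x$ are treated in the same way. For the products $e_je_k$, we use $\eps|a_j - a_k| \ge \frac45L|c_j - c_k|/\eps^2$ and $|1 - c_jc_k| \le 1 - c_j^2 + |c_j - c_k|$.

We will also use the following consequences of Theorem \ref{thm:AK}, \eqref{thetac} and \eqref{inter}. On $-1 \le y \le 1$,
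\begin{equation}\label{sizes}
\partial_y\theta^\ba = V\eta^\ba + \cO(\eps^4\fe), \qquad |\partial_x\theta_j| + |\partial_x\partial_y\theta_j| = \cO(\eps^3e_j),
\end{equation}
and all the other derivatives of $\theta_j$ of order two or three are $\cO(\eps^4e_j)$.

\begin{proof}[Proof of Lemma \ref{lem:pos}]
Choose $j$ so that $|a_j - a_j'|$ is maximal. We have $\|Q_\lambda(\cdot - s) - Q_\lambda\|_{L^2} \ge C^{-1}\min\{1,|s|\}$, and $\eps^{-2}\eta_{c_j}(\cdot/\eps)$ tends to $Q_{\lambda_j}$ in $H^1$ as $\eps \to 0$. So the required lower bound holds for $\eta_{c_j}(\cdot - a_j) - \eta_{c_j}(\cdot - a_j')$. This function differs from $\varphi_j(\eta^\ba - \eta^{\ba'})$ by $\cO(\iota\eps^{3/2}\min\{1,\eps|\ba - \ba'|\})$ in $L^2$. This follows from \eqref{inter}, applied either to each chain or to the derivative along the segment $[\ba,\ba']$. The first claim is proved.

By \eqref{thetac} and \eqref{inter}, we have
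$$(1 - V^2)(\eta_j')^2 + (\eta_j'')^2 + (\partial_x^2\theta_j)^2 + (\partial_x\partial_y\theta_j - V\eta_j')^2 = \cO(\eps^8\fe).$$
The second claim follows by integration along $[\ba,\ba']$, since $A(s + s') \le C(A(s) + s'^2)$.
\end{proof}

\begin{lemma}\label{lem:quad}
There exists $\Lambda_0 > 0$ such that, for $\ba \in \cP(t)$ and $g \in H^1(\R)$,
\begin{align*}
\cQ(g) &:= \int_\R\big(\gamma g_x^2 + (1 - V^2 + 3\eta^\ba)g^2\big)\\
&\ge \Lambda_0\int_\R\big(g_x^2 + (1 - V^2)g^2\big) - C\sum_j\Big(\eps^{-1}\Big(\int_\R g\eta_j\Big)^2 + \eps^{-3}\Big(\int_\R g\eta_j'\Big)^2\Big).
\end{align*}
\end{lemma}

\begin{proof}
The operator $-\gamma\partial_X^2 + \lambda + 3Q_\lambda$ is coercive in $H^1$ on the orthogonal complement of $Q_\lambda$ and $Q_\lambda'$ (see \cite{Weinstein,MMT}). Its quadratic form at $G$ is therefore at least
$$C^{-1}\|G\|_{H^1}^2 - C\Big(\int GQ_\lambda\Big)^2 - C\Big(\int GQ_\lambda'\Big)^2.$$
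Write $g(x) = \eps^2G(\eps x)$. Then $\eps^{-5}\cQ(g)$ is the quadratic form at $G$ of $-\gamma\partial_X^2 + \mathcal V$, where $\mathcal V := \eps^{-2}(1 - V^2 + 3\eta^\ba)$. Take a partition $\sum_{j=0}^N\phi_j^2 = 1$ with $\phi_j' = \cO(1/L)$, such that, for $j \ge 1$, $\phi_j = 1$ when $|X - \eps a_j| \le \nu L/10$ and $\phi_j = 0$ when $|X - \eps a_j| \ge \nu L/5$. The form at $G$ equals the sum of the forms at $\phi_jG$, up to $\cO(L^{-2}\|G\|_{L^2}^2)$.

On $\supp\phi_j$ with $j \ge 1$, we have $V = c_j$ and $\mathcal V = \lambda_j + 3Q_{\lambda_j}(X - \eps a_j) + \cO(\eps^2 + \iota)$. On $\supp\phi_0$, we have $\mathcal V = \eps^{-2}(1 - V^2) + \cO(\iota)$, and $\eps^{-2}(1 - V^2) \ge \nu$. Finally, the functions $\phi_jQ_{\lambda_j}(\cdot - \eps a_j)$ and $\phi_jQ'_{\lambda_j}(\cdot - \eps a_j)$ differ from $\eps^{-2}\eta_j(\cdot/\eps)$ and its derivative by $\cO(\eps + \iota)$ in $L^2$. We sum the resulting inequalities and absorb the errors.
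\end{proof}

\subsection{Expansion of the energy and of the localized momenta}

\begin{proof}[Proof of Proposition \ref{prop:coer}]
We write $(\eta^*,\theta^*) := R_\ba$. We fix $\delta \in (0,1]$ with $\beta\delta^2 \le 2\Lambda_0$, and define $\uz$ and $z$ by Lemma \ref{lem:sun} and \eqref{z}. By \eqref{rho}, \eqref{sup}, \eqref{bad} and \eqref{z3},
\begin{equation}\label{small}
\begin{gathered}
\|\zeta\|_{L^2} + \|z\|_{H^1} + \|\nabla f\|_{L^2} \le C\eps^{3/2}\rho, \qquad \|\zeta\|_{L^\infty} \le C\eps^2\rho,\\
\int|\zeta\zeta_x| \le C\eps^4\rho^2, \qquad |\cB| \le C\eps^5\rho^2, \qquad \int(\zeta - \uz) \le C\eps^7\rho^3.
\end{gathered}
\end{equation}
In this proof, the sign $\approx$ denotes equality up to a term
$$\cO(\mathrm{Err}), \qquad \mathrm{Err} := \eps^5\big((\eps + \rho)\rho^2 + \iota\big).$$

\step{1}{Completion of the square.}
By \eqref{steady} and \eqref{inter}, the function
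$$r := V\eta^* - \theta^*(x,\eta^*) = \sum_j\big((V - c_j)\eta_j - \theta_j(x,\eta^*) + \theta_j(x,\eta_j)\big)$$
satisfies $|r| + |r_x| \le C\eps^4\iota\fe$. Let $\varpi(y) := \min\{1,2(1+y)\}$ and
$$\tilde z := Vz - \theta^*(x,\eta^* + z) + \theta^*(x,\eta^*) + r\varpi.$$
The function $Z := \theta^* + \tilde z$ vanishes on the bottom and equals $V\eta$ on the surface. Hence \eqref{green} gives the exact identity
\begin{equation}\label{square}
\cF = \frac12\cK - \frac12\int_\Omega|\nabla Z|^2 + \int_\R\Big(\frac{\eta^2}{2} + \beta A(\eta_x)\Big), \qquad \cK := \int_\Omega|\nabla(f - \tilde z)|^2.
\end{equation}

\step{2}{The terms of order zero and one.}
Let $\Omega^*$ be the domain below $\eta^*$, and let $(U,W)$ be the value of $(\theta_y^*,-\theta_x^*)$ at $(x,\eta^*(x))$. By \eqref{sizes} and \eqref{small},
$$\int_\Omega|\nabla\theta^*|^2 \approx \int_{\Omega^*}|\nabla\theta^*|^2 + \int_\R(U^2 + W^2)\zeta.$$
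Next, we integrate $\int_\Omega\nabla\theta^*\cdot\nabla\tilde z$ by parts. By \eqref{laplace}, the interior term is bounded by $C\eps^4\sum_j\int e_j(\eta - \eta_j)^2 \approx 0$. On the surface $y = \eta$, we have
\begin{align*}
\tilde z &= r + (V - U)\zeta + \cO(\eps^4\zeta^2),\\
\theta_y^* - \eta_x\theta_x^* &= U + \eta_x^*W + \cO\big(\eps^4\fe|\zeta| + \eps^3\fe|\zeta_x|\big).
\end{align*}
It follows that
$$\int_\Omega\nabla\theta^*\cdot\nabla\tilde z \approx \int_\R(V - U)(U + \eta_x^*W)\zeta.$$
We expand the last integral in \eqref{square} by means of \eqref{A2}, and obtain
$$\cF \approx \cF_0 + \int_\R\cF_1\zeta + \frac12\cK - \frac12\int_\Omega|\nabla\tilde z|^2 + \int_\R\Big(\frac{\zeta^2}{2} + \beta A(\zeta_x)\Big),$$
where
\begin{align*}
\cF_0 &:= -\frac12\int_{\Omega^*}|\nabla\theta^*|^2 + \int_\R\Big(\frac{(\eta^*)^2}{2} + \beta A(\eta_x^*)\Big),\\
\cF_1 &:= \eta^* - \beta\,\partial_xA'(\eta_x^*) - \tfrac12(U^2 + W^2) - (V - U)(U + \eta_x^*W).
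\end{align*}
For a single wave with $V = c$, the first equation in \eqref{steady} gives $W = (U - c)\eta_c'$, and the second one then gives $\cF_1 = 0$. For the chain, $\cF_1$ thus consists of terms $\cO(\eps^2|V - c_j|e_j)$ and $\cO(\eps^4e_je_k)$ with $j \ne k$. By \eqref{inter}, $\cF_1 = \cO(\eps^4\iota\fe)$, so that $\int\cF_1\zeta \approx 0$.

For a single wave, \eqref{green} with $Z = \theta_c$ shows that $\cF_0 = E - cP$. For the chain, the density of $\cF_0 - \cF^*$ is
$$\sum_{j<k}\big((1 - c_jc_k)\eta_j\eta_k + \cO(\eps^6e_je_k)\big) = \cO(\eps^6\iota\fe).$$
Hence $\cF_0 \approx \cF^*$.

\step{3}{The quadratic terms.}
By \eqref{sizes} and the bound on $V_x$,
\begin{align*}
\tilde z_y &= \big(V(1 - \eta^*) + \cO(\eps^4)\big)z_y + r\varpi',\\
\tilde z_x &= \big(V(1 - \eta^*) + \cO(\eps^4)\big)z_x + \cO(\eps^3|z|) + r_x\varpi.
\end{align*}
We combine these with \eqref{z2}, \eqref{small}, and the identity $V^2\eta^* = \eta^* + \cO(\eps^4)$. This gives
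$$\int_\Omega\tilde z_y^2 \approx \int_\R(V^2 - 3\eta^*)\zeta^2, \qquad \int_\Omega(\tilde z_y - V\zeta)^2 \approx 0, \qquad \int_\Omega\tilde z_x^2 \le \frac13\int_\R\uz_x^2 + C\,\mathrm{Err}.$$
By Step 2, we have therefore
\begin{equation}\label{expansion}
\cF - \cF^* \approx \frac12\cK + \frac12\int_\R(1 - V^2 + 3\eta^*)\zeta^2 + \beta\int_\R A(\zeta_x) - \frac12\int_\Omega\tilde z_x^2.
\end{equation}
Moreover $\cK \le C\eps^5\rho^2 + C\,\mathrm{Err}$, which proves the first inequality in \eqref{upper}. Conversely,
\begin{equation}\label{converse}
\eps^5\rho^2 \le C\Big(\cK + \mathcal X + \int_\R\big(\uz_x^2 + (1 - V^2)\uz^2\big) + \mathrm{Err}\Big),
\end{equation}
where $\mathcal X := \int(A(\zeta_x) - A(\uz_x))$ is non-negative by \eqref{bad}. We have $A(s) \ge (\frac12 - \frac18\delta^2)s^2$ for $|s| \le \delta$, and $\beta - \frac13 = \gamma$. Hence \eqref{expansion} and the choice of $\delta$ give
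$$\cF - \cF^* \ge \frac12\cK + \beta\mathcal X + \frac12\cQ(\uz) - \frac{\Lambda_0}{4}\int_\R\uz_x^2 - C\,\mathrm{Err}.$$
We apply Lemma \ref{lem:quad} to $\uz$. By \eqref{small}, we may replace $\uz$ by $\zeta$ in the scalar products. Under \eqref{orth}, we conclude from \eqref{converse} that
\begin{equation}\label{lower0}
\cF - \cF^* \ge C^{-1}\eps^5\rho^2 - C\eps^{-1}\sum_j\Big(\int_\R\zeta\eta_j\Big)^2 - C\,\mathrm{Err}.
\end{equation}

\step{4}{The localized momenta.}
By \eqref{green},
$$P_j = \int_\Omega\nabla(\theta^* + f)\cdot\nabla(\varphi_j\eta^*\varpi + \varphi_jz).$$
We estimate the four resulting terms, using $\partial_x\varphi_j = \cO(\eps)$. By \eqref{small}, the product of $f$ and $\varphi_jz$ is $\cO(\eps^3\rho^2)$.

The product of $\theta^*$ and $\varphi_jz$ equals $\int\varphi_jV\eta^*\zeta + \cO(\eps^4\rho)$, by \eqref{sizes}. So does the product of $f$ and $\varphi_j\eta^*\varpi$, because $f_x$ and $f_y - V\zeta$ are $\cO(\eps^{5/2}\rho)$ in $L^2(\Omega)$. By \eqref{inter}, $\int\varphi_jV\eta^*\zeta = c_j\int\zeta\eta_j + \cO(\eps^3\iota)$.

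In the product of $\theta^*$ and $\varphi_j\eta^*\varpi$, we replace $\theta^*$ by $\theta_j$ and $\varphi_j\eta^*$ by $\eta_j$, at the cost $\cO(\eps^3\iota)$. The integrand is then $\cO(\eps^6e_j)$ for $y > -1/2$. We may thus replace $\Omega$ by the domain below $\eta_j$, at the cost $\cO(\eps^7(\rho + \iota))$. By \eqref{green}, what remains is $P_j^*$. In total,
$$P_j - P_j^* = 2c_j\int_\R\zeta\eta_j + \cO\big(\eps^3((\eps + \rho)\rho + \iota)\big).$$
This proves the second inequality in \eqref{upper}. Inserted in \eqref{lower0}, it gives \eqref{lower} for $\eps$ and $\rho_1$ small enough.
\end{proof}

\section{Dynamical properties}\label{sec:dyn}

\subsection{Monotonicity of the localized momentum}

We write $u_\flat := u|_{y=-1}$ and $\varsigma := A'(\eta_x)$. Recall that $\av{\cdot}$ denotes the integral over the depth. The conservation law in the next lemma is a rearrangement of one in \cite[Section 2]{AIT}.

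\begin{lemma}\label{lem:flux}
Every solution satisfies
\begin{equation}\label{rellich}
\cN = \tfrac12u_\flat^2 + \partial_x\av{uw}, \qquad \eta\cN = \tfrac12\av{u^2 - w^2} - \tfrac12u_\flat^2 + \partial_x\av{yuw}.
\end{equation}
Moreover $\partial_t(\eta\psi_x) + \partial_xS = 0$, where
$$S := \frac{\eta^2}{2} + \av{u^2 - w^2} - \frac{u_\flat^2}{2} + \beta\Big(1 - \frac{1}{\sqrt{1+\eta_x^2}} + \eta_x\varsigma\Big) + \partial_x\big(\av{yuw} - \beta\eta\varsigma\big).$$
\end{lemma}

\begin{proof}
Since $\bu$ is free of divergence and curl,
\begin{equation}\label{CR}
\partial_x(uw) = \tfrac12\partial_y(u^2 - w^2), \qquad \partial_y(uw) = -\tfrac12\partial_x(u^2 - w^2).
\end{equation}
Integrating the first identity against $1$ and $y$ gives \eqref{rellich}. Since $\psi_x = u + \eta_xw$ on the surface, the second identity gives
$$\eta_t\psi_x + \eta_x\cN = \big(uw - \tfrac12\eta_x(u^2 - w^2)\big)\big|_{y=\eta} = -\tfrac12\partial_x\av{u^2 - w^2}.$$
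We insert this in $\partial_t(\eta\psi_x) = \partial_x(\eta\psi_t) + \eta_t\psi_x - \eta_x\psi_t$, and use $\eta_x\varsigma_x = -\partial_x(1+\eta_x^2)^{-1/2}$. We find the flux
$$-\eta\psi_t - \tfrac12\eta^2 + \tfrac12\av{u^2 - w^2} + \beta\big(1 - (1+\eta_x^2)^{-1/2}\big).$$
It equals $S$ by \eqref{WW} and \eqref{rellich}.
\end{proof}

The term $-\av{w^2}$ in $S$ is the obstruction to positivity. The correction below reverses its sign.

\begin{proof}[Proof of Proposition \ref{prop:mono}]
We drop the index $j$ from $I_j$, $\chi_j$, $\ell_j$, $\cW_j$ and $\cD_j$. We set $\xi := (x - x_j)/\ell$, $b := b_0(\xi)$ and $\sigma := c_j + (c_{j+1} - c_j)\xi$. Then
$$\chi_x = b^2/\ell, \qquad \chi_t = -\sigma\chi_x, \qquad |\sigma| \le 1 - \nu\eps^2 \text{ on } \cW.$$
We call \emph{cut-off} a function $g$ supported in $\cW$ such that $|\partial_x^kg| \le C\ell^{-k}$ for $k \le 2$. The functions $b$, $\ell b_x$ and $\ell b_t$ are cut-offs. Let $\omega := \omega_0\eps^2$ with $\omega_0 \le 1$. The constants below do not depend on $\omega_0$. Since $\beta > 1/3$, we can fix $\kappa$ and $\kappa_1$ such that
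\begin{equation}\label{kappa}
\frac{1}{6\beta} < \kappa_1 < \frac32\kappa - 1, \qquad \kappa < 1.
\end{equation}

Set $\cR := \cD/(\eps\ell)$, and write $\simeq$ for equality up to $\cO(\cR)$. Recall that $\ell^{-1} \le \eps$. In $L^2$ over $\cW$, or over the part of $\Omega$ above $\cW$, the functions $\eta$, $u$, $\theta$ and $m$ are $\cO(\eps^{-1}\cD^{1/2})$, while $w$ and $\varsigma$ are $\cO(\cD^{1/2})$. The integral of a product of one function of each kind, with a coefficient which is $\cO(\ell^{-1})$ and supported in $\cW$, is therefore $\simeq 0$. We use this rule whenever a derivative falls on a cut-off.

\step{1}{Preliminary estimates.}
Let $h := 1 - \omega$, $\cS := \R\times(-1,-\omega)$ and $m^\omega := \theta(x,-\omega)$. Above $\cW$, the strip $\cS$ lies in the fluid, and the layer between $\cS$ and the surface has thickness at most $2\omega$. Let $\cM := (1 - \beta\partial_x^2)^{-1}$, and let $g$ be a cut-off.

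Denote by $\Theta_g$ the harmonic function in $\cS$ with the same boundary values as $g\theta$. Its Fourier transform in $x$ is $\widehat{gm^\omega}(k)\sinh(k(1+y))/\sinh(kh)$. Since $\Delta(g\theta) = -2g_xw + g_{xx}\theta$, the Poincar\'e inequality gives
\begin{equation}\label{harm}
\|g\theta - \Theta_g\|_{H^1(\cS)} \le C\ell^{-1}\cD^{1/2}.
\end{equation}
We claim that
\begin{equation}\label{good}
\|\partial_x\cM(g\eta)\|_{H^1} + \|\partial_x\cM(gm)\|_{H^1} \le C\cD^{1/2}.
\end{equation}
Indeed, $(g\eta)_x$ is the sum of a function of size $\cO(\cD^{1/2})$ in $L^2$ and a function of size $\cO(\cD)$ in $L^1$, and $\cM$ maps both spaces into $H^1$. Next, $\|g(m - m^\omega)\|_{L^2} \le C\omega^{1/2}\eps^{-1}\cD^{1/2} \le C\cD^{1/2}$. Finally, by \eqref{harm},
$$\|\partial_x\cM(gm^\omega)\|_{H^1}^2 \le C\int_\R\frac{k^2}{1+|k|}|\widehat{gm^\omega}|^2\,dk \le C\|\partial_x\Theta_g\|_{L^2(\cS)}^2 \le C\cD.$$

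If $v \in H^1(\R)$ is supported in $\cW$, then \eqref{green} with $Z = v\varpi$ gives
\begin{equation}\label{trace}
\Big|\int_\R v\psi_x\Big| \le C\eps^{-1}\cD^{1/2}\|v\|_{H^1}.
\end{equation}
Lastly, we integrate the first identity in \eqref{CR} against $y + \omega$ over $(-1,-\omega)$. On $\cW$, this gives
$$hu_\flat^2 = \int_{-1}^{-\omega}(u^2 - w^2)\,dy + 2\,\partial_x\int_{-1}^{-\omega}(y + \omega)uw\,dy,$$
so that
\begin{equation}\label{bottom}
\int_\R g^2u_\flat^2 \le (1 + C\omega)\int_\R g^2\av{u^2} + C\cR.
\end{equation}
In particular, $\int_{\supp b}u_\flat^2 \le C\eps^{-2}\cD$.

\step{2}{The corrected momentum.}
We set
$$\bar\eta := \cM(b\eta), \qquad \bar m := \cM(bm), \qquad \cC := \beta\int_\R b\,\bar\eta_x\psi_x, \qquad \tilde I := I + \frac{\kappa}{\ell}\,\cC.$$
By \eqref{good} and \eqref{trace}, $|\cC| \le C\cD/\eps$. This proves the first claim of the proposition. By Lemma \ref{lem:flux},
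\begin{equation}\label{dI}
\ell\tilde I' \simeq \int_\R b^2\Big(\frac{\eta^2}{2} + \av{u^2 - w^2} - \frac{u_\flat^2}{2} + \beta\Big(1 - \frac{1}{\sqrt{1+\eta_x^2}} + \eta_x\varsigma\Big)\Big) - \int_\R\sigma b^2\eta\psi_x + \kappa\,\cC'.
\end{equation}
We have $(b\eta)_t = -(bm)_x + b_xm + b_t\eta$ and $-\beta\bar m_{xx} = bm - \bar m$. By \eqref{good} and \eqref{trace}, the terms of $\cC'$ which contain $b_x m$ or $b_t$ are $\simeq 0$. Hence
\begin{equation}\label{dC}
\cC' \simeq \int_\R b^2m\psi_x - \int_\R b\bar m\psi_x + \int_\R\beta(b\bar\eta_x)_x\big(\eta + \cN - \beta\varsigma_x\big).
\end{equation}

\step{3}{The first two terms in \eqref{dC}.}
By \eqref{green} with $Z = b^2\theta$,
$$\int_\R b^2m\psi_x \simeq \int_\R b^2\av{u^2 + w^2}.$$
For the second term, we use \eqref{green} with $Z = b\bar m\min\{1,(1+y)/h\}$, together with \eqref{harm} and \eqref{good}. We get
$$\int_\R b\bar m\psi_x \simeq \int_\cS\nabla\Theta_b\cdot\nabla\Big(\bar m\,\frac{1+y}{h}\Big) - \int_\R\int_{-\omega}^\eta bw\,\bar m_x\,dy\,dx.$$
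The first integral on the right is the scalar product of $bm$ with the image of $bm^\omega$ under the Fourier multiplier
$$\frac{k\coth(hk)}{1+\beta k^2} \le \frac{1 + h^2k^2/3}{h(1+\beta k^2)} \le \frac1h.$$
Moreover $m^2$ and $(m^\omega)^2$ are at most $(1+\omega)\av{u^2}$ on $\cW$, and $\|\bar m_x\|_{L^2} \le C\|bm\|_{L^2}$. With $\kappa_2 := \frac12(\frac32\kappa - 1 - \kappa_1) > 0$, Young's inequality then gives
\begin{equation}\label{first}
\int_\R b^2m\psi_x - \int_\R b\bar m\psi_x \ge \int_\R b^2\big((1 - \kappa_2)\av{w^2} - C\omega\av{u^2}\big) - C\cR.
\end{equation}

\step{4}{The last term in \eqref{dC}.}
We have
$$\beta(b\bar\eta_x)_x = b(\bar\eta - b\eta) + \beta b_x\bar\eta_x.$$
The kernel of $\cM$ is a multiple of $e^{-|x|/\sqrt\beta}$, and $b$ is $C\ell^{-1}$-Lipschitz. Hence
\begin{equation}\label{point}
|\bar\eta| + |\bar\eta_x| + |\bar\eta_{xx}| \le C\omega(b + \ell^{-1}).
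\end{equation}
Using \eqref{good} and integrating by parts, we find
$$\int_\R\beta(b\bar\eta_x)_x(\eta - \beta\varsigma_x) \simeq \int_\R(\bar\eta - b\eta)\,b\eta + \beta\int_\R b\bar\eta_x\varsigma - \beta\int_\R b^2\eta_x\varsigma.$$
Since $|\varsigma - \eta_x| \le A(\eta_x)$, we can replace $\varsigma$ by $\eta_x$ in the second integral on the right, at the cost $C\omega\int b^2A(\eta_x) + C\cR$. This integral then cancels the first one, because
$$\beta\int_\R b\bar\eta_x\eta_x \simeq \beta\int_\R\bar\eta_x(b\eta)_x = \int_\R(b\eta - \bar\eta)\,b\eta.$$

It remains to treat $\cN$. Write $\beta(b\bar\eta_x)_x = -b^2\eta + v$, where $v := b\bar\eta + \beta b_x\bar\eta_x$. By \eqref{point}, $|v| + |v_x| \le C\omega(b^2 + \ell^{-1})$. The first identity in \eqref{rellich} and \eqref{bottom} give
$$\Big|\int_\R v\cN\Big| \le C\omega\int_\R b^2\av{u^2 + w^2} + C\cR.$$
The second identity in \eqref{rellich} gives $\int b^2\eta\cN \simeq \frac12\int b^2(\av{u^2 - w^2} - u_\flat^2)$.

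We insert these estimates and \eqref{first} in \eqref{dC} and \eqref{dI}. The resulting coefficients of $\av{u^2}$ and $u_\flat^2$ are $1 - \frac\kappa2 - C\omega$ and $-\frac{1-\kappa}{2}$. By \eqref{bottom}, we arrive at
\begin{equation}\label{dI2}
\begin{split}
\ell\tilde I' \ge{}& \int_\R b^2\Big(\frac{\eta^2}{2} + \Big(\frac12 - C\omega\Big)\av{u^2} + (\kappa_1 + \kappa_2 - C\omega)\av{w^2} + \beta A_\kappa(\eta_x) - C\omega A(\eta_x)\Big)\\
&- \int_\R\sigma b^2\eta\psi_x - C\cR,
\end{split}
\end{equation}
where
$$A_\kappa(s) := 1 - \frac{1}{\sqrt{1+s^2}} + \frac{(1-\kappa)s^2}{\sqrt{1+s^2}}.$$

\step{5}{The motion of the wall.}
We compute $A_\kappa'(s) = s(1+s^2)^{-3/2}\big(1 + (1-\kappa)(2+s^2)\big)$. Since $\kappa < 1$, there is $\delta \in (0,1]$ such that $A_\kappa'(s) \ge \min\{s,\delta\}$ for all $s \ge 0$. Let $\Phi$ be the even convex function such that $\Phi(0) = 0$ and $\Phi'(s) = \min\{s,\delta\}$ for $s \ge 0$. Then $C^{-1}A \le \Phi \le A_\kappa$.

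Take a cut-off $0 \le g \le 1$ which is equal to one near $\supp b$. We apply Lemma \ref{lem:sun} and \eqref{z} with this $\delta$, with $\eta^* = 0$ and with $\zeta = g\eta$. Note that $\int A(\zeta_x) \le C\cD$ and $\uz_x^2 = 2\Phi(\uz_x)$. On $\supp b$, \eqref{z2} gives
$$\av{z_y^2} \le (1 + C\omega)\eta^2 + C\omega\,\Phi(\uz_x), \qquad \av{z_x^2} \le \Big(\frac23 + C\omega\Big)\Phi(\uz_x).$$
The components of $\cB$ have length at most one, so that $b^2$ varies by $\cO(\ell^{-1})$ on each of them. Hence $\int b^2\Phi(\uz_x) \le \int b^2\Phi(\eta_x) + C\cR$. By \eqref{green} with $Z = \sigma b^2z$ and Young's inequality,
\begin{align*}
\int_\R\sigma b^2\eta\psi_x &\simeq \int_\Omega\sigma b^2(uz_y - wz_x) \le \int_\Omega b^2\Big(\frac{|\sigma|}{2}(u^2 + z_y^2) + \kappa_1w^2 + \frac{z_x^2}{4\kappa_1}\Big)\\
&\le \int_\R b^2\Big(\Big(\frac{1 - \nu\eps^2}{2} + C\omega\Big)\big(\av{u^2} + \eta^2\big) + \kappa_1\av{w^2} + \Big(\frac{1}{6\kappa_1} + C\omega\Big)\Phi(\eta_x)\Big) + C\cR.
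\end{align*}
Combining this with \eqref{dI2}, we obtain
$$\ell\tilde I' \ge \int_\R b^2\Big(\Big(\frac{\nu\eps^2}{2} - C\omega\Big)\big(\av{u^2} + \eta^2\big) + (\kappa_2 - C\omega)\av{w^2} + \Big(\beta - \frac{1}{6\kappa_1} - C\omega\Big)\Phi(\eta_x)\Big) - C\cR.$$
By \eqref{kappa}, the three coefficients are positive when $\omega_0$ is small enough. Thus $\ell\tilde I' \ge -C\cR$, which is the second claim.
\end{proof}

\subsection{The relative energy inequality}

\begin{proof}[Proof of Proposition \ref{prop:rel}]
Set $\bv := \bu - \bU$, $s := \eta_x$, $s^* := \eta_x^*$ and $D := A'(s) - A'(s^*)$. With the notation \eqref{A2}, we define
$$\cE := \frac12\int_\Omega|\bv|^2 + \int_\R\Big(\frac{\zeta^2}{2} + \beta\cA(s,s^*)\Big).$$
It is equivalent to $d^2$ by \eqref{A2}. We will use the bound $D^2 + |D\zeta_x| \le CA(\zeta_x)$.

The dynamic pressure $p := -\phi_t - \frac12|\bu|^2$ satisfies $\bu_t + \bu\cdot\nabla\bu + \nabla p = 0$ in $\Omega$, and $p = \eta - \beta\,\partial_xA'(s)$ on the surface. The field $\bv$ is divergence-free and tangent to the bottom. Therefore
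\begin{equation}\label{kin}
\frac{d}{dt}\,\frac12\int_\Omega|\bv|^2 = -\int_\Omega\bv\cdot(\bv\cdot\nabla\bU + \mathbf r_2) - \int_\R(p - p^*)|_{y=\eta}\,n\,dx,
\end{equation}
where $n := \bv\cdot(-\eta_x,1)$ on the surface. The first integral on the right is $\cO(\eps^3\cE + \Res\,\cE^{1/2})$. Setting $\Gamma(x) := \theta^*(x,\eta) - \theta^*(x,\eta^*)$, we have
$$n = \zeta_t + \Gamma_x + r_1, \qquad (p - p^*)|_{y=\eta} = \zeta - \beta D_x - r_3 - \big(p^*(x,\eta) - p^*(x,\eta^*)\big).$$
Let $z$ be given by \eqref{z} with $\delta = 1$. By the divergence theorem and \eqref{z3},
$$\int_\R\big(r_3 + p^*(x,\eta) - p^*(x,\eta^*)\big)n = \int_\Omega\bv\cdot\nabla\big(r_3 + p^*(x,\eta^* + z) - p^*(x,\eta^*)\big),$$
which is $\cO(\Res\,\cE^{1/2} + \eps^3\cE)$. Next, $\int(\zeta - \beta D_x)r_1 = \cO(\Res\,\cE^{1/2})$. By \eqref{A1},
$$\int_\R(\zeta - \beta D_x)\zeta_t = \frac{d}{dt}\int_\R\Big(\frac{\zeta^2}{2} + \beta\cA(s,s^*)\Big) + \cO(\eps^3\cE).$$
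It remains to show that $\int\zeta\Gamma_x$ and $\int D\Gamma_{xx}$ are $\cO(\eps^3\cE)$.

Denote by $U^\Sigma$ and $U^*$ the values of $U$ at $(x,\eta)$ and $(x,\eta^*)$, and similarly for its derivatives. We have
$$\Gamma_x = U^*\zeta_x + \cO\big(\eps^3|\zeta|(1 + |\zeta_x|)\big).$$
The bound on $\int\zeta\Gamma_x$ follows by integrating $U^*\zeta\zeta_x$ by parts. Since $W_y = -U_x$, we also have
$$\Gamma_{xx} = U^\Sigma s_x - U^*s_x^* + U_y^\Sigma(s^2 - s^{*2}) + 2U_x^\Sigma\zeta_x + \cO(\eps^3|\zeta|).$$
Moreover $\partial_x\cA(s,s^*) = Ds_x - A''(s^*)\zeta_xs_x^*$, so that by \eqref{A1},
$$D(U^\Sigma s_x - U^*s_x^*) = U^\Sigma\,\partial_x\cA(s,s^*) + \cO\big(\eps^3(\zeta^2 + A(\zeta_x))\big).$$
We integrate by parts, using $\partial_x(U^\Sigma) = U_x^\Sigma + sU_y^\Sigma$. The terms which are quadratic in the slope combine into
$$\int_\R D\Gamma_{xx} = \int_\R U_y^\Sigma\,s\,\big(D\zeta_x - \cA(s,s^*)\big) + \cO(\eps^3\cE).$$
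Now $D\zeta_x - \cA(s,s^*) = \cA(s^*,s)$. This is $\cO(\min\{1,\zeta_x^2\})$, because $sA'(s) - A(s)$ is bounded. Its product with $s$ is therefore $\cO(A(\zeta_x))$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:chain}]
We apply Proposition \ref{prop:rel} to the chain with positions $\ba + (t - t_0)\bc \in \cP(t)$, and to
$$p^* := \sum_jp_j, \qquad p_j := c_j\partial_y\theta_j - \tfrac12|\nabla\theta_j|^2.$$
Its assumptions follow from \eqref{sizes}. By \eqref{steady},
\begin{align*}
r_1 &= \partial_x\sum_j\big(\theta_j(x,\eta^*) - \theta_j(x,\eta_j)\big),\\
r_3 &= \sum_j\big(p_j(x,\eta^*) - p_j(x,\eta_j)\big) + \beta\,\partial_x\Big(A'(\eta_x^*) - \sum_jA'(\eta_j')\Big).
\end{align*}
Hence $r_1$, $\partial_xr_1$ and $\partial_xr_3$ are $\cO(\eps^5\iota\fe)$, by \eqref{inter} and \eqref{sizes}. So are the cross terms $\bU_j\cdot\nabla\bU_k$ in $\mathbf r_2$, where $\bU_j$ is the velocity of the $j$-th wave. The contribution of the $j$-th wave alone to $\mathbf r_2$ has modulus $|\Delta\theta_j|\,|\bU_j - (c_j,0)|$. By \eqref{laplace}, this is $\cO(\eps^4|\zeta| + \eps^6\iota\fe)$ in $\Omega$. Therefore $\Res \le C(\eps^{9/2}\iota + \eps^4\cE^{1/2})$, and we conclude by the Gronwall lemma.
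\end{proof}

\appendix
\section{The Korteweg-de Vries approximation}\label{sec:kdv}

The computation below is the classical consistency of the long-wave expansion (see e.g. \cite{SW,Lannes}), written in the form required by Proposition \ref{prop:rel}.

\begin{proof}[Proof of Corollary \ref{cor:kdv}]
Let $Y := 1 + y$, and evaluate $q^\pm$ and their derivatives at $(\eps^3t,\eps(\pm x - t))$. We set
\begin{gather*}
k^\pm := -\frac{(q^\pm)^2}{4} + \Big(\frac13 - \frac\beta2\Big)q^\pm_{XX}, \qquad v := \sum_\pm\pm\big(\eps^2q^\pm + \eps^4k^\pm\big),\\
\eta^* := \eps^2(q^+ + q^-), \qquad \theta^* := Yv - \frac{Y^3}{6}v_{xx},\\
p^* := \eta^* - \beta\,\partial_xA'(\eta_x^*) + \int_y^{\eta^*}(W_t + UW_x + WW_y)\,dy'.
\end{gather*}
By \eqref{kdv1}, the functions $\eta^*$ and $v$ are $\cO(\eps^2\sum_je^{-\mu\eps|x - c_jt|})$, and each derivative in $t$ or $x$ gains a factor $\eps$. All the remainders below have these two properties, with the indicated power of $\eps$. In particular, $(\eta^*,\theta^*,p^*)$ satisfies the bounds in Proposition \ref{prop:rel}, and $(\eta^*,\theta^*)$ differs from $R^\KdV$ by $\cO(\eps^{7/2})$ in $H^1(\R)\times H^1(\Omega)$.

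By the definition of $p^*$, both $r_3$ and the vertical component of $\mathbf r_2$ vanish. We have
$$U = v - \tfrac12Y^2v_{xx}, \qquad W = -Yv_x + \cO(\eps^5), \qquad p^* = \eta^* - \beta\eta^*_{xx} - \tfrac12(1 - Y^2)v_{xt} + \cO(\eps^6).$$
Denoting by $r_2$ the horizontal component of $\mathbf r_2$, we deduce that
\begin{align*}
r_1 &= \eta^*_t + v_x + (\eta^*v)_x - \tfrac16v_{xxx} + \cO(\eps^7),\\
r_2 &= v_t + \eta^*_x + vv_x - \beta\eta^*_{xxx} - \tfrac12v_{xxt} + \cO(\eps^7).
\end{align*}
If $q^- = 0$, the terms of order $\eps^3$ cancel. Dropping the superscript, the terms of order $\eps^5$ are respectively
$$q_\tau + k_X + 2qq_X - \tfrac16q_{XXX} \qquad \text{and} \qquad q_\tau - k_X + qq_X + \big(\tfrac12 - \beta\big)q_{XXX}.$$
Both are equal to $\frac12(2q_\tau + 3qq_X - \gamma q_{XXX}) = 0$. The case $q^+ = 0$ is symmetric. In general, the only additional terms of order $\eps^5$ are products of the two families, whose speeds differ by at least one. By \eqref{kdv1}, and after decreasing $\mu$,
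$$\Res \le C\big(\eps^{13/2} + \eps^{9/2}e^{-\mu\eps|t|}\big).$$
As long as $d(t;R^\KdV(t)) \le 2\eps^{5/2}$, we have $\eta = \cO(\eps^2)$ by \eqref{sup}. Proposition \ref{prop:rel} and the Gronwall lemma then give the stated inequality. A continuity argument completes the proof.
\end{proof}

\end{document}
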